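# On Very Exotic Spheres and the Links of a Class of Smoothable Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The link of an isolated complete intersection singularity bounds a parallelizable manifold. We determine in which dimensions this persists for all smoothable singularities with highly connected, stably parallelizable link. It holds in every complex dimension $n\ge3$ except $n=12$. There we construct weighted homogeneous Gorenstein singularities whose links represent the non-zero class $\eta^3\bar\kappa\in\operatorname{coker}(J)_{23}$. They are cut out of the product of an affine space with the closure of the minimal nilpotent orbit of $E_8$. The same orbit gives a Stein domain, defined by polynomial equations and inequalities, whose boundary is an exotic $23$-sphere of this class. This is a geometric construction of the kind asked for by Burklund and Senger.

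## 1. Introduction

The link of an $n$-dimensional isolated hypersurface singularity is $(n-2)$-connected and bounds a parallelizable manifold [14]. The same is true for complete intersections [8]. Brieskorn [3] realized every homotopy $(2n-1)$-sphere which bounds a parallelizable manifold as such a link. The other homotopy spheres are called *very exotic*. To our knowledge, their smooth structures have not been detected on any highly connected link. We show that one class of them does occur.

**(a) Homotopy spheres.** Throughout, $n\ge3$. By Kervaire and Milnor [13], the group of homotopy $(2n-1)$-spheres fits into an exact sequence
$$0\to bP_{2n}\to\Theta_{2n-1}\to\operatorname{coker}(J)_{2n-1}\to0,$$
where $bP_{2n}$ consists of the boundaries of parallelizable manifolds. We write $[\Sigma]$ for the image of $\Sigma$ in the last group.

**(b) The invariant $\chi^2$.** A stable vector bundle over an $11$-connected space has a first obstruction class $\chi$ of degree $12$, with coefficients in $\pi_{12}BO=\mathbb Z$. It satisfies $p_3=\pm240\chi$. For a complex bundle we have $\chi=\pm\mathrm{ch}_6$, because $\pi_{12}BU\to\pi_{12}BO$ is bijective.

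Let $F$ be a compact oriented $24$-manifold such that $p_3(F)$ has a lift $\hat p_3\in H^{12}(F,\partial F;\mathbb Q)$. We put
$$\chi^2(F):=240^{-2}\langle\hat p_3^{\,2},[F,\partial F]\rangle .$$
This number is independent of the lift.

The next theorem builds on work of Wall [17] and of Burklund, Hahn and Senger [4], among others.

**Theorem 1.1** (Burklund–Senger [5, Thms. 1.2, 1.4]).

1. *For $n\ne9,12$, a homotopy $(2n-1)$-sphere which bounds an $(n-1)$-connected manifold lies in $bP_{2n}$.*
2. *A homotopy $23$-sphere $\Sigma$ bounds an $11$-connected manifold if and only if $[\Sigma]\in\{0,\eta^3\bar\kappa\}$.*
3. *Every closed smooth $11$-connected $24$-manifold has $\chi^2\equiv0\pmod4$.*

**(c) Stein fillings.** Bowden, Crowley and Stipsicz conjectured that only the spheres in $bP_{2n}$ bound Stein domains [2, Conj. 5.9]. It is shown in [5] that the spheres of class $\eta^3\bar\kappa$ are the only exceptions. That proof is an abstract existence argument, whereas Brieskorn's spheres come with equations. This led to the following question.

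**Question 1.2** ([5, Question 1.8]). Is there an explicit geometric construction of a Stein fillable contact structure on a sphere of class $\eta^3\bar\kappa$, preferably one which shows what is special about this dimension and this class?

An isolated singularity is *smoothable* if it has a flat deformation with smooth general fibre. Its link then bounds a Stein domain, the Milnor fibre. This domain need not be parallelizable.

**(d) Main results.** Let $O\subset\mathfrak e_8$ be the minimal nilpotent orbit of the complex Lie algebra $\mathfrak e_8$. It has dimension $58$, and its closure is $Y=O\cup\{0\}$.

**Theorem 1.3.**

1. *Let $L$ be the link of a smoothable isolated singularity of dimension $n\ne12$. If $L$ is $(n-2)$-connected and stably parallelizable, then it bounds a parallelizable manifold.*
2. *There is a weighted homogeneous, normal, Gorenstein, smoothable isolated singularity*
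$$X=\{f_1=\dots=f_{58}=0\}\subset Y\times\mathbb C^{12}$$
*of dimension $12$ whose link $L$ is $10$-connected and stably parallelizable, but bounds no parallelizable manifold. The torsion of $H_{11}(L;\mathbb Z)$ is cyclic of odd order. With any stable framing, $L$ represents $\eta^3\bar\kappa\in\operatorname{coker}(J)_{23}$. Moreover,*
$$L\cong L_0\,\#\,\Sigma,\qquad[\Sigma]=\eta^3\bar\kappa,$$
*where $L_0$ bounds a parallelizable manifold.*

Part (1) is a short consequence of Theorem 1.1, and the work lies in part (2). The link in (2) is a Sasakian manifold. It is homeomorphic to the boundary of a parallelizable manifold, but not diffeomorphic to any such boundary.

**Theorem 1.4.** *Let $V$ be the intersection of $O$ with a general affine subspace of codimension $46$, and let $g$ be a general polynomial of degree $5$ on $\mathfrak e_8$. There is a polynomial $p\in\mathbb C[\tau]$ such that, for large $R$, the Stein domain obtained by rounding the corners of*
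$$W=\{(y,\tau)\in V\times\mathbb C\;:\;g(y)=p(\tau),\ |\tau|\le1,\ \|y\|\le R\}$$
*is $11$-connected, has intersection form $E_8$, and satisfies $\chi^2(W)=2$. Its boundary is a homotopy sphere of class $\eta^3\bar\kappa$.*

**Remark 1.5.** (i) Contact connected sums of $\partial W$ with Brieskorn spheres give Stein fillable structures on all spheres of class $\eta^3\bar\kappa$. No $h$-principle is used. The polynomial $p$ is obtained from vanishing paths whose homology classes we prescribe; we do not list its coefficients.

(ii) The geometric source of the dimension $23=2\cdot12-1$ is that $O\simeq E_8/E_7$ is exactly $11$-connected, and that its tangent bundle generates $\pi_{12}BO$ on the bottom cell. The identification of the resulting class with $\eta^3\bar\kappa$ still rests on Theorem 1.1.

(iii) We do not show that a very exotic sphere is itself a link. For smoothable singularities, Theorem 1.3 (1) and its proof exclude all such spheres except those of class $\eta^3\bar\kappa$.

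## 2. On the cohomology of the minimal orbit

**(a) Roots and tangent weights.** Let $\Phi\subset\mathbb R^8$ be the root system of $E_8$. It consists of the vectors $\pm e_i\pm e_j$ and the vectors $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. Two roots are *neighbours* if their scalar product is $1$.

The quotient $M=O/\mathbb C^*$ by the scalars is a projective homogeneous variety of dimension $57$. The maximal torus $T$ fixes exactly the $240$ root lines in $M$. The tangent weights at the point belonging to $\alpha$ are
$$-\alpha\quad\text{and}\quad\beta-\alpha\quad(\beta\text{ a neighbour of }\alpha).\tag{2.1}$$
Note that $\beta\mapsto\alpha-\beta$ permutes the $56$ neighbours of $\alpha$.

We regard weights as linear functions of $a\in\operatorname{Lie}T=\mathbb C^8$, and denote the product of the weights (2.1) by $E_\alpha(a)$. Let $x$ be the equivariant class $\mathrm{ch}_6(TM)$. Its restriction $x_\alpha(a)$ to the point $\alpha$ is the sum of the sixth powers of the weights (2.1), divided by $720$.

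Let $\sigma$ be the reflection $e_7\mapsto-e_7$, and put $\alpha_i=e_8+e_i$ for $1\le i\le7$. Then
$$x_{\alpha_i}(a)-x_{\sigma\alpha_i}(\sigma a)=\prod_{j\le7,\ j\ne i}a_j.\tag{2.2}$$
Indeed, the integral roots contribute equally to both terms. The half-integral roots contribute to the difference the degree $6$ part of
$$e^{(a_8+a_i)/2}\prod_{j\le7,\ j\ne i}\bigl(e^{a_j/2}-e^{-a_j/2}\bigr).$$

**Proposition 2.1.** *The orbit $O$ is $11$-connected, and $H^{12}(O;\mathbb Z)\cong\mathbb Z$ is generated by $\chi(TO)$.*

*Proof.* The connectivity and the group $H^{12}$ are known (see [15]); we recall the argument. For $i\le6$, the Schubert classes in $H^{2i}(M)$ correspond to the roots of height $29-i$. There is one such root for $i\le5$, and there are two for $i=6$. By Chevalley's formula, the $i$-th power of the hyperplane class is the sum of these classes. The Gysin sequence of $O\to M$ gives the assertion on cohomology. Since the Euler class generates $H^2(M)$, the space $O$ is simply connected.

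The root lines of $\alpha_1,\dots,\alpha_7$ span a standard representation of $SL_7$. They therefore span a linear subspace $\Pi\cong\mathbb P^6$ of $M$. Likewise the $\sigma\alpha_i$ give a subspace $\Pi'$. We localize at $a$ on $\Pi$ and at $\sigma a$ on $\Pi'$. By (2.2) and Lagrange interpolation,
$$\int_\Pi x-\int_{\Pi'}x=\sum_{i=1}^7\ \prod_{j\le 7,\ j\ne i}\frac{a_j}{a_j-a_i}=1 .$$
Both subspaces have degree one, so $[\Pi]-[\Pi']$ lifts to $H_{12}(O;\mathbb Z)$. The bundle $TO$ is stably the pull-back of $TM$, so $\mathrm{ch}_6(TO)$ takes the value $1$ on this lift. $\square$

We shall use two Lefschetz theorems ([9], [7, Part II, §§1.2–1.3]). Let $U$ be a smooth connected locally closed subvariety of dimension $d$ in an affine space.

* **(L1)** For a general affine subspace $A$ of codimension $k$, the inclusion $U\cap A\to U$ is $(d-k)$-connected.
* **(L2)** Let $H$ be any linear subspace of codimension $k$, let $S$ be a small sphere about $0$, and let $H_\delta$ be a sufficiently thin neighbourhood of $H$. Then $U\cap S\cap H_\delta\to U\cap S$ is $(d-k-1)$-connected.

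**(b) Weighted gradings.** Take $c\in\mathbb Z$ and $a$ in the $E_8$ lattice. Let $\mathbb C^*$ act with weight $c$ on the Cartan subalgebra and with weight
$$w_\alpha=c+\alpha(a)$$
on the root space of $\alpha$. This action preserves $O$. If all weights are positive, then $\mathbf P=O/\mathbb C^*$ is a compact orbifold.

Let $h$ be the generator of $H^2(BS^1)$, and put
$$I_k(c,a)=\int_{\mathbf P}x^kh^{57-6k},\qquad k=0,1,2.$$
The localization formula for circle actions on manifolds with boundary [12], applied to the tautological disc bundle over $M$, gives
$$I_k=\sum_{\alpha\in\Phi}\frac{x_\alpha(a)^k}{w_\alpha\,E_\alpha(a)}.\tag{2.3}$$

This rational function is homogeneous of degree $6k-58$. *It has poles only along the hyperplanes $w_\alpha=0$.* To see this, let $\zeta\in H^2_T(M)$ be the class with restrictions $\zeta_\alpha=\alpha$. Then (2.3) equals $\int_Mx^k/(c+\zeta)$. Since $\prod_\alpha(\alpha-\zeta)=0$, the class $c+\zeta$ divides $\prod_\alpha w_\alpha$.

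**Lemma 2.2.** *Let $z_1,\dots,z_k$ be variables of positive weights $b_1,\dots,b_k$. Let $f_1,\dots,f_l$, with $l\ge k$, be weighted homogeneous functions on $Y\times\mathbb C^k$ of degrees $d_j$, where $b_j\mid d_j$ for $j\le k$. Suppose that their common zeros other than the origin lie in $O\times\mathbb C^k$ and are cut out transversally. Let $Z$ be the quotient of this set of zeros by $\mathbb C^*$. Then*
$$\int_Z\omega=\frac{d_1\cdots d_l}{b_1\cdots b_k}\int_{\mathbf P}\omega\,h^{l-k}\qquad\text{for all }\omega\in H^*(\mathbf P;\mathbb Q).$$

*Proof.* The tuples $f$ without common zeros on $\{0\}\times(\mathbb C^k\smallsetminus0)$ form a Zariski open, hence connected, set. Each of them is a section of $\bigoplus\mathcal O(d_j)$ with compact zero set on the total space of $\bigoplus\mathcal O(b_j)\to\mathbf P$. So they all define the same compactly supported Euler class. Compute it with $f_j=z_j^{d_j/b_j}$ for $j\le k$ and $f_j=0$ for $j>k$. $\square$

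Formula (2.3) and Lemma 2.2 hold, with the same proofs, for the minimal orbit $O'$ of $\mathfrak{so}_{16}$. This orbit has dimension $26$. It is $2$-connected, since it is the $\mathbb C^*$-bundle of a generator of the Picard group of the Grassmannian of isotropic planes.

## 3. The singularities and the proof of Theorem 1.3

**(a) Choice of the grading.** Let $s=2^m$ with $m\ge6$, and put
$$\boxed{\,a=(1,1,2,2,3,3,-s,14),\qquad c=3s-14.\,}\tag{3.1}$$
All weights are positive. As $m\to\infty$, the pair $(c,a)$ converges $2$-adically to $(-14,a^0)$, where
$$a^0=(1,1,2,2,3,3,0,14).$$
Exactly two roots satisfy $\alpha(a^0)=14$, namely
$$\theta_1=e_8+e_7,\qquad\theta_2=e_8-e_7.$$
Their weights are $w_{\theta_1}=2s$ and $w_{\theta_2}=4s$.

Let $n_i$ be the dimension of the subset of $Y$ fixed by the $2^i$-th roots of unity. We write $v$ for the $2$-adic valuation.

**Lemma 3.1.** *The subset of $O$ fixed by $-1$ is $O'$, and the $n_i$ are as follows.*

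| $i$ | $0$ | $1$ | $2$ | $3$ | $4$ | $5,\dots,m+2$ | $>m+2$ |
|---|---|---|---|---|---|---|---|
| $n_i$ | $58$ | $26$ | $13$ | $7$ | $3$ | $1$ | $0$ |

*In particular, $\sum_{i\ge1}n_i=m+47$. Moreover, $v(E_{\theta_1}(a^0))=v(E_{\theta_2}(a^0))=45$.*

*Proof.* Put $\Phi_r=\{\alpha:r\mid w_\alpha\}$ for $r=2^i\ge2$. For $r\le32$, this is the set of roots with $\alpha(a^0)\equiv14\pmod r$.

Each component of the fixed set in $O$ lies over a smooth projective $T$-stable subvariety of $M$. Hence it meets the root line of some $\alpha\in\Phi_r$. By (2.1), its dimension is one more than the number of neighbours of $\alpha$ in $\Phi_r$. For $r=2$ one must add a further $1$, for the weight $-\alpha$.

*The case $r=2$.* The set $\Phi_2$ consists of $48$ integral and $64$ half-integral roots. Since $c$ is even, $-1$ acts as an involutive automorphism of $\mathfrak e_8$. Its fixed algebra has dimension $120$, so it is $\mathfrak{so}_{16}$. The roots of $\mathfrak{so}_{16}$ are all conjugate, so the fixed set in $O$ is $O'$. Each root has $24$ neighbours in $\Phi_2$.

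*The case $r=4$.* Let $\alpha\in\Phi_4$. Its $24$ neighbours in $\Phi_2$ form pairs $\beta,\alpha-\beta$. Their values on $a^0$ are even and add up to $2$ modulo $4$. So exactly $12$ neighbours lie in $\Phi_4$.

*The cases $r=8,16$.* The table lists the $28$ roots of $\Phi_8$, up to the coordinate transpositions $(12),(34),(56)$. The first five rows make up $\Phi_{16}$.

| $\alpha$ | number | $\alpha(a^0)$ | neighbours in $\Phi_8$ | neighbours in $\Phi_{16}$ |
|---|---|---|---|---|
| $e_8\pm e_7$ | 2 | $14$ | 6 | 2 |
| $-e_3\pm e_7$ | 4 | $-2$ | 6 | 2 |
| $e_1-e_5$ | 4 | $-2$ | 6 | 2 |
| $-e_1-e_2$ | 1 | $-2$ | 6 | 0 |
| $\frac12(+,-,+,+,+,+,+,-)$ | 2 | $-2$ | 2 | 1 |
| $e_5+e_6$ | 1 | $6$ | 2 | |
| $\frac12(-,-,+,-,+,-,+,+)$ | 4 | $6$ | 6 | |
| $\frac12(+,+,-,-,+,-,-,+)$ | 2 | $6$ | 6 | |
| $\frac12(+,-,+,+,-,-,-,+)$ | 2 | $6$ | 6 | |
| $\frac12(+,-,+,-,-,-,-,-)$ | 4 | $-10$ | 6 | |
| $\frac12(-,-,-,-,+,-,+,-)$ | 2 | $-10$ | 6 | |

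*The case $r\ge32$.* Only the orthogonal roots $\theta_1,\theta_2$ can remain. Their weights are $2^{m+1}$ and $2^{m+2}$.

Finally, evaluate the tangent weights at $\theta_1$ or $\theta_2$ on $a^0$. By the above, the numbers of values divisible by $2,4,8,16,32$ are $25,12,6,2,0$. Their sum is $45$. $\square$

Let $I_0'$ be the analogue of $I_0$ for $O'$, with all weights halved.

**Lemma 3.2.** *For all large $m$,*
$$v(I_0)=-m-47,\qquad v\bigl(I_2-I_1^2/I_0\bigr)=-m-42,\qquad v(I_0')=-m-21.$$

*Proof.* Remove the terms of $\theta_1$ and $\theta_2$ from (2.3). We claim that the remaining sum is regular at $(-14,a^0)$. The only denominators in it which vanish there are roots $\gamma$ with $\gamma(a^0)=0$. Neither $I_k$ nor the two removed terms has a pole along such a hyperplane, and the claim follows.

Put $R_j=E_{\theta_j}(a^0)^{-1}$ and $\xi_j=x_{\theta_j}(a^0)$. In $\mathbb Q_2$ we obtain
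$$\lim_{m\to\infty}sI_k=\tfrac12R_1\xi_1^k+\tfrac14R_2\xi_2^k .$$
Here $v(R_j)=-45$, and $\xi_1-\xi_2=36$ by (2.2) with $i=7$. Thus the limit of $sI_0$ has valuation $-47$. Also
$$\lim_{m\to\infty}s^2(I_0I_2-I_1^2)=\tfrac18R_1R_2\cdot36^2$$
has valuation $-89$. This proves the first two equalities.

For $O'$, the product $E_{\theta_j}$ is replaced by the product of the halves of the $25$ even tangent weights. This has valuation $20$. The weights of $\theta_1,\theta_2$ become $s$ and $2s$, and the same argument gives the third equality. $\square$

Fix such an $m$. Lift a generator of $H^{12}(O;\mathbb Z)$ to a class $\tilde\chi\in H^{12}_{S^1}(O;\mathbb Z)$, and put
$$\rho=I_0^{-1}\int_{\mathbf P}\tilde\chi\,h^{51}\in\mathbb Q.$$
Choose an odd positive integer $N$ with $N^6\rho\in\mathbb Z[\frac12]$.

*From now on we use the weights $(Nc,Na)$.* We pull $\tilde\chi$ back along the $N$-th power map of $S^1$, and keep the notation $\mathbf P,I_k,I_0',\rho$ for the new action. The numbers $n_i$ and the valuations in Lemma 3.2 are unchanged, and now
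$$\rho\in\mathbb Z[\tfrac12].\tag{3.2}$$

**(b) The equations.** Give eight coordinates of $\mathbb C^{12}$ the weight $1$, and the other four the weight $2$. Let $D$ be a large odd number divisible by the odd parts of all weights. Choose degrees $d_j=2^{v_j}D$, for $1\le j\le58$, such that exactly $n_i$ of them are divisible by $2^i$, for each $i$. Then
$$v(d_1\cdots d_{58})=m+47.\tag{3.3}$$
Let $f_j$ be a general weighted homogeneous polynomial of degree $d_j$ on $\mathfrak e_8\times\mathbb C^{12}$. Let $X\subset Y\times\mathbb C^{12}$ be their common zero scheme.

**Proposition 3.3.** *The set $X\smallsetminus0$ lies in $O\times\mathbb C^{12}$ and is cut out transversally. The group $\mathbb C^*$ acts freely on it, except along the smooth four-dimensional subvariety $X\cap(O'\times\mathbb C^4)$, where the stabilizer is $\{\pm1\}$. The singularity $X$ is normal, Gorenstein and smoothable.*

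*Proof.* Stratify the non-zero points $(y,z)$ of $Y\times\mathbb C^{12}$ by the order $r$ of the stabilizer and by the vanishing of $y$ and of $z$. Consider a stratum with $v(r)=i$.

The $f_j$ with $r\nmid d_j$ vanish identically on it, and there are $n_i$ other equations. At a point of the stratum, $r$ is the greatest common divisor of the weights of the non-zero coordinates. Since $D$ is large, each of the $n_i$ remaining degrees is the degree of a monomial which does not vanish there. By Bertini's theorem, these equations cut the stratum transversally in codimension $n_i$. The zero set is a union of orbits, so it is empty if the stratum has dimension at most $n_i$.

This excludes all strata with $y=0$ or $z=0$, and hence all strata with $r>2$. It also settles the stratum with $r=1$.

For $r=2$, the $26$ equations of even degree cut out a smooth four-dimensional subset of $O'\times\mathbb C^4$. The normal space to $O'\times\mathbb C^4$ in $O\times\mathbb C^{12}$ has dimension $40$. At each point in question some coordinate $z_k$ of weight $2$ is non-zero. Multiplying coordinates of odd weight by powers of $z_k$, we can prescribe the normal derivatives of the $32$ equations of odd degree arbitrarily. Non-surjective $32\times40$ matrices have codimension $9>4$. Hence general $f_j$ are transversal at these points too.

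The cone $Y$ is Gorenstein, because $M$ is arithmetically Cohen–Macaulay with canonical bundle $\mathcal O(-29)$. So the complete intersection $X$ is Gorenstein. It is normal by Serre's criterion.

Add a variable $u$ of weight $1$, and consider for general $t\in\mathbb C^{58}$ the family
$$\mathcal X=\{f_j=t_ju^{d_j},\ 1\le j\le58\}\subset Y\times\mathbb C^{12}\times\mathbb C.$$
It is flat over the $u$-line. Its fibre $F=\{f=t\}$ over $u=1$ misses $\{0\}\times\mathbb C^{12}$ and is smooth. $\square$

**(c) The link.** Let $L$ be the link of $X$, and put $Z=L/S^1$. Cohomology has integer coefficients unless we say otherwise.

**Proposition 3.4.** *The link $L$ is $10$-connected and stably parallelizable. We have $H^{12}_{S^1}(L)\cong\mathbb Z$, and the torsion of $H^{12}(L)\cong H_{11}(L)$ is cyclic of odd order.*

*Proof.* Embed $O\times\mathbb C^{12}$ by the graph of $f$, and apply (L2). The thin neighbourhood occurring there retracts onto $L$. So $L\to O$ is $11$-connected, and $L$ is $10$-connected. By the Gysin sequence, $H^{10}_{S^1}(L)=\mathbb Zh^5$, and $H^{11}_{S^1}(L)$ injects into the torsion-free group $H^{11}(L)$.

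*The fixed set.* Let $K\subset L$ be the $7$-manifold fixed by $-1$. By (L2) for $O'\times\mathbb C^4$, it is $2$-connected. The group $S^1/\{\pm1\}$ acts freely on $K$. The quotient $C$ is a simply connected $6$-manifold with torsion-free cohomology, and the Euler class $e$ generates $H^2(C)$. Lemma 2.2 gives
$$\int_Ce^3=I_0'\prod_{2\mid d_j}\frac{d_j}2 .$$
This number has valuation $(-m-21)+(m+47-26)=0$. Thus the even cohomology of $C$, localized at $2$, is $\mathbb Z_{(2)}[e]/(e^4)$.

The Borel construction of $K$ is a circle bundle over $C\times\mathbb{CP}^\infty$ with Euler class $\pm(2h-e)$. Hence
$$H^*_{S^1}(K)=H^*(C)[h]/(2h-e).$$
In degrees above $6$ these are finite $2$-groups. In particular, $H^{10}_{S^1}(K)\cong\mathbb Z/16$, with generator $h^5$.

*The free part.* The quotient $Z^\circ=(L\smallsetminus K)/S^1$ is an oriented $22$-manifold, and $H^*_c(Z^\circ)=H^*_{S^1}(L,K)$. Consider the exact sequence
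$$H^9_{S^1}(K)\to H_c^{10}(Z^\circ)\to\mathbb Zh^5\to\mathbb Z/16\to H_c^{11}(Z^\circ)\to H^{11}_{S^1}(L).$$
The map to $\mathbb Z/16$ is onto. So $H^{11}_c(Z^\circ)$ is torsion-free, and $H_c^{10}(Z^\circ)$ is generated by $16h^5$ modulo torsion.

Since $K$ has codimension $16$, Poincaré duality gives
$$H^{12}_{S^1}(L)\cong H^{12}(Z^\circ)\cong\operatorname{Hom}(H_c^{10}(Z^\circ),\mathbb Z)\cong\mathbb Z .$$
Under this isomorphism $h^6$ corresponds to
$$\nu=16\int_Zh^{11}=d_1\cdots d_{58}\,I_0 .$$
By (3.3) and Lemma 3.2, the integer $\nu$ is odd. The Gysin sequence
$$0\to\mathbb Z/\nu\to H^{12}(L)\to H^{11}_{S^1}(L)$$
now determines the torsion.

*The tangent bundle.* The stable tangent bundle of $L$ is pulled back from $O$. By Proposition 2.1, its first obstruction is, up to sign, the image of $\tilde\chi$ in $H^{12}(L)$. Lemma 2.2 shows that $\tilde\chi=\rho h^6$ in $H^{12}_{S^1}(L)\otimes\mathbb Q$. By (3.2), a power of $2$ kills the obstruction, which must therefore vanish. The only further obstruction lies in $H^{23}(L;\pi_{23}BO)=0$. $\square$

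By weighted homogeneity, the affine variety $F$ is diffeomorphic to the interior of the Milnor fibre. We use the same letter for both.

**Proposition 3.5.** *We have $v(\chi^2(F))=1$.*

*Proof.* The compact orbifold $\bar F=(\mathcal X\smallsetminus0)/\mathbb C^*$ is the disjoint union of $F$ and $Z$. Put
$$\omega=x-(I_1/I_0)\,h^6 .$$
Then $\int_Z\omega h^5=0$ by Lemma 2.2. Since $H^{12}(Z;\mathbb Q)=\mathbb Qh^6$, the class $\omega$ vanishes on $Z$. Hence $\omega|_{\bar F}$ comes from $H^{12}_c(F;\mathbb Q)$.

On $F$, the class $h$ and the Chern classes $c_1,\dots,c_5$ vanish. So $\omega|_F=\mathrm{ch}_6(TF)=\pm p_3(F)/240$. By Lemma 2.2,
$$\chi^2(F)=\int_{\bar F}\omega^2=\frac{d_1\cdots d_{58}}{16}\Bigl(I_2-\frac{I_1^2}{I_0}\Bigr).$$
The valuation of this number is $(m+47)-4-(m+42)=1$. $\square$

**(d) Bordism.**

**Lemma 3.6.** *Let $F$ be any Stein domain of complex dimension $n$ whose boundary $L$ is $(n-2)$-connected and stably framed.*

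1. *There is a homotopy sphere $\Sigma$, framed cobordant to $L$, which bounds an $(n-1)$-connected manifold.*
2. *If $\Sigma\in bP_{2n}$, then $L$ bounds a parallelizable manifold.*
3. *If $n=12$ and $L$ bounds a parallelizable manifold, then $\chi^2(F)\in4\mathbb Z$.*

*Proof.* (1) Framed surgery in odd dimensions [13] gives a framed cobordism $B$ from $L$ to a homotopy sphere $\Sigma$. Interior surgeries make $B$ $(n-1)$-connected. Since $F$ is Stein, it arises from $L$ by attaching cells of dimension at least $n$. So $F\cup_LB$ is $(n-1)$-connected.

(2) Glue to $B$ a parallelizable manifold bounded by $\Sigma$. The only obstruction to matching the two stable framings lies in the top cohomology of the union. This group vanishes because the union is connected with non-empty boundary. For such a manifold, stable parallelizability implies parallelizability.

(3) Make the parallelizable manifold $11$-connected by surgery, and glue it to $F$. As in (1), the result is a closed $11$-connected manifold. Its class $p_3$ vanishes on the parallelizable part, so its invariant $\chi^2$ equals $\chi^2(F)$. Apply Theorem 1.1 (3). $\square$

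**Proof of Theorem 1.3.** (1) For $n\ne9$, combine Lemma 3.6 (1), (2) with Theorem 1.1 (1).

For $n=9$, the Milnor fibre has the homotopy type of a wedge of $8$-spheres with $9$-cells attached. These spheres come from $L$, so the real tangent bundle is stably trivial on them. The map $\pi_8BU\to\pi_8BO$ is injective, so the complex tangent bundle is stably trivial on them too. Since $\pi_9BU=0$, the Milnor fibre is parallelizable.

(2) Take the singularity of Propositions 3.3 and 3.4. By Proposition 3.5 and Lemma 3.6 (3), its link bounds no parallelizable manifold. For any framing, the sphere $\Sigma$ of Lemma 3.6 therefore lies outside $bP_{24}$. Theorem 1.1 (2) gives $[\Sigma]=\eta^3\bar\kappa$. Finally, $L_0=L\,\#\,(-\Sigma)$ is framed null-cobordant. $\square$

## 4. A global construction of the exotic sphere

Let $V$ be as in Theorem 1.4. It is a smooth affine variety of dimension $12$. Its projective closure is smooth and transversal to the hyperplane at infinity. By (L1) and Proposition 2.1, $V$ is $11$-connected and there is a class
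$$z\in H_{12}(V)\quad\text{with}\quad\langle\chi(TV),z\rangle=1.\tag{4.1}$$

**(a) Vanishing classes.** The leading form of $g$ cuts the divisor at infinity transversally. Let $\mathcal A$ be the affine space of all polynomials with this leading form. For all members of $\mathcal A$, the level sets in $V$ are locally trivial at infinity. Their critical points stay bounded over compact subsets of $\mathcal A$.

Thus $g:V\to\mathbb C$ is a Lefschetz fibration. Its regular fibre $P$ is $10$-connected, and $H_{11}(P)$ is free, say of rank $\mu$. There is an exact sequence
$$0\to H_{12}(V)\to\Lambda\xrightarrow{\ \partial\ }H_{11}(P)\to0,\qquad\Lambda=H_{12}(V,P).$$
The thimbles of a distinguished system of paths form a basis of $\Lambda$. We give $\Lambda$ the skew-symmetric form pulled back from $H_{11}(P)$. Let $\Delta\subset\Lambda$ be the set of classes of oriented thimbles over all vanishing paths, simple or not.

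Normal bundles of embedded $11$-spheres define a quadratic refinement of the intersection form of $P$ modulo $2$ [13, 17]. Let $q:\Lambda\to\mathbb Z/2$ be its pull-back. It vanishes on $H_{12}(V)$ and takes the value $1$ on $\Delta$.

The next proof follows the method used by Beauville [1] for monodromy groups of hypersurfaces. We refer to [6] for Picard–Lefschetz theory.

**Lemma 4.1.** *The set $\Delta$ contains six classes with intersection diagram $E_6$. It contains every $\lambda\in\Lambda$ with $q(\lambda)=1$ and $\langle\lambda,\Lambda\rangle=\mathbb Z$.*

*Proof.* The terms of degree at most $4$ allow us to prescribe any $4$-jet at a point of $V$. So some member of $\mathcal A$ has an $E_6$ singularity on $V$. Hence some distinguished basis contains six classes with diagram $E_6$.

The discriminant in $\mathcal A$ is irreducible, being the image of an affine bundle over $V$. It is finite over the quotient of $\mathcal A$ by the constants. So the fundamental group of its complement is generated by loops in the line $g+\mathbb C$.

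It follows that all thimble classes are conjugate, up to sign, under the group generated by the Picard–Lefschetz transvections of $\Lambda$. Two classes with product $1$ also supply the change of sign. So $\Delta$ is a single orbit, it generates $\Lambda$, and it contains a pair with product $1$. This means that $(\Lambda,\Delta)$ is a *vanishing lattice*.

We now use two published results.

* Suppose that the diagram of a basis over $\mathbb F_2$ is connected and contains an induced $E_6$. Let $q$ be the quadratic refinement equal to $1$ on the basis. Then the vectors outside the radical with $q=1$ form one orbit under the group generated by the transvections in the basis vectors ([16, Thm. 6.2]; see also [11]).
* In a skew-symmetric vanishing lattice, $\lambda\in\Delta$ if and only if $\lambda\in\Delta+2\Lambda$ and $\langle\lambda,\Lambda\rangle=\mathbb Z$ (Janssen [11, Thm. 2.9]).

Our diagram is connected modulo $2$, since all basis vectors lie in one orbit. The lemma follows. $\square$

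Choose two adjacent classes $\delta_1,\delta_2$ in the $E_6$ configuration. By Lemma 4.1,
$$\delta_1':=\delta_1+z\in\Delta .$$
Thus $\delta_1$ and $\delta_1'$ have homologous vanishing cycles, but $\chi$ takes the value $1$ on their difference.

Let $U\subset H_{11}(P)$ be the orthogonal complement of $\partial\delta_1$ and $\partial\delta_2$. The space $U/2U$ contains a non-degenerate four-dimensional subspace coming from $E_6$. Hence it contains vectors $u',u''$ with $q(u')=q(u'')=0$ and $\langle u',u''\rangle=1$. For any $u$ orthogonal to both, either $u$ or $u+u'+u''$ has $q=0$. So the vectors with $q=0$ span $U/2U$.

Every basis of $U/2U$ lifts to a basis of $U$. We can therefore choose $u_1,\dots,u_{\mu-2}\in\Lambda$ with $q(u_k)=0$ whose images form a basis of $U$. By Lemma 4.1,
$$\gamma_k:=\delta_1+u_k\in\Delta .$$
The images of $\delta_1,\delta_2,\gamma_1,\dots,\gamma_{\mu-2}$ form a basis of $H_{11}(P)$.

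**(b) Proof of Theorem 1.4.** Choose immersed vanishing paths which leave the base point in the following order and have the following classes:
$$\boxed{\,\delta_1',\delta_2,\ \delta_1,\delta_2,\ \delta_1,\delta_2,\ \delta_1,\delta_2,\ \delta_1,\delta_2,\ \gamma_1,\dots,\gamma_{\mu-2}.\,}\tag{4.2}$$
Thicken their union to an immersion of a disc into $\mathbb C$, such that only the $\mu+8$ end points map to critical values of $g$. Give the disc the induced complex structure and uniformize it. After shrinking it slightly, approximate the immersion by a polynomial $p$ which is locally injective on the closed unit disc.

Define $W$ with this $p$. The projection $W\to V$ is a local biholomorphism. For large $R$, the function $\tau$ makes $W$ a Lefschetz fibration over the disc, with fibre $P\cap\{\|y\|\le R\}$ and thimbles mapping to the classes (4.2). Its boundary is the open book whose monodromy is the product of the corresponding Dehn twists.

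The vanishing cycles generate $H_{11}(P)$, so $W$ is $11$-connected. The group $H_{12}(W)$ is the group of relations among them, and no relation involves a $\gamma_k$. Write $r_1,t_1,\dots,r_5,t_5$ for the coefficients of the first ten thimbles. Then
$$H_{12}(W)=\Bigl\{(r;t)\in\mathbb Z^5\times\mathbb Z^5:\ \sum r_i=\sum t_i=0\Bigr\}.$$

The intersection form depends only on the order and the intersection numbers of the vanishing cycles. With a suitable orientation of $\delta_2$, it is
$$(r;t)^2=\sum r_i^2+\sum t_i^2+2\sum_{i\le j}r_it_j.\tag{4.3}$$
The same data arise from the Milnor fibre of $z_1^5+z_2^3+z_3^2+\dots+z_{13}^2$, fibred by a perturbation of $z_1$. So (4.3) is the unimodular form $E_8$ [3, 10]. Since $W$ is an $11$-connected Stein domain, $\partial W$ is a homotopy sphere.

The class $(r;t)$ maps to $r_1z\in H_{12}(V)$. By (4.1), $\chi(TW)$ is the functional $r_1$. Polarizing (4.3), one finds that this functional is the product with
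$$w=(2,0,-1,-1,0;\ -1,-1,0,1,1).$$
Consequently,
$$\chi^2(W)=w^2=6+4-8=2 .$$
By Lemma 3.6 (3), the sphere $\partial W$ does not lie in $bP_{24}$. Theorem 1.1 (2) gives $[\partial W]=\eta^3\bar\kappa$. $\square$
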